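# Point sets with few directions lie on a conic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that $n$ points in the real plane determine at most $Kn$ directions, and that no line contains more than $K$ of them, where $K\le \exp((\log n)^{c_0})$. We prove that, for large $n$, all but at most $2K$ of the points lie on a conic. This proves Elekes's conjecture on sets with few directions. For large $n$ it also proves Jamison's conjecture on sets in general position, in the optimal range.

## 1. Introduction

Ungar [U] proved that $n$ noncollinear points determine $d\ge 2\lfloor n/2\rfloor$ directions. The inverse problem asks which sets determine few directions. There are three main conjectures.

**Elekes's conjecture** [E2]. For all $C$ and $m\ge6$, every sufficiently large set with $d\le Cn$ has $m$ points on a possibly degenerate conic. This has been open even for $m=6$ (see [P1]). It was known for sets on an algebraic curve of bounded degree, by Elekes and Szabó [ES], with quantitative bounds by Raz, Sharir and de Zeeuw [RSZ]. Solymosi [So] treated sets in convex position.

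**Jamison's polygon conjecture** [J2]. A set with no three collinear points and $d\le 2n-O(1)$ lies in an affinely regular $d$-gon. Jamison proved this for $d=n$ and Pilatte [P1] for $d=n+1$. Pilatte [P2] announced the range $d\le n+cn^{1/6}$, and restated the conjecture with the range $d<3n/2$.

**Jamison's classification conjecture** [J1]. Every large noncollinear set with $d=n-1$ belongs to one of four families. Fernández-Merchant and Hämäläinen [FH] proved this for centrally symmetric sets in which every line with three points passes through the centre.

Our theorem assumes no convexity, symmetry or algebraic structure.

**Theorem 1.** There are absolute constants $c_0>0$ and $n_0$ with the following property. Let $P\subset\mathbb R^2$ have $n\ge n_0$ points and determine $d$ directions. Suppose that
$$d\le n\exp((\log n)^{c_0})$$
and that no line contains more than $\exp((\log n)^{c_0})$ points of $P$. Then a nondegenerate conic contains all but at most $2d/n$ points of $P$. If $d\le1.9n$, the only possible exception is the centre of the conic.

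The first corollary is immediate.

**Corollary 2.** Elekes's conjecture holds for all $C$ and $m$. Moreover, for large $n$, any $n$ points with no six on a conic determine more than $n\exp((\log n)^{c_0})$ directions.

**Corollary 3.** Let $n$ be large and $d<3n/2$. Suppose that no line contains more than $\exp((\log n)^{c_0})$ points of $P$. Up to an affine map, $P$ is one of the following:

1. a set of vertices of a regular $d$-gon, possibly together with its centre if $d$ is even;
2. two regular $\frac{n-1}2$-gons inscribed in one circle, together with the centre. In this case $d\ge 3(n-1)/2$.

In case 1, if the centre is present then it is collinear with two of the chosen vertices. So the polygon conjecture holds for large $n$ whenever $d<3(n-1)/2$. This range is optimal: for odd $k$, a regular $k$-gon, its rotation by $90^\circ$, and the centre have no three points collinear and determine $3k$ directions.

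Corollary 3 also proves the classification conjecture for large sets with at most $\exp((\log n)^{c_0})$ points on a line. We do not settle it for sets with longer lines.

**Sharpness of Theorem 1.**

- The square grid shows that a hypothesis on lines is necessary.
- Adding the centre and $k$ symmetric pairs of points to a large even regular polygon shows that $2d/n$ is optimal up to an additive constant.
- We cannot take $c_0>1/2$. Generic projections of lattice points on a sphere have no three points collinear and satisfy $|P-P|\le n\exp(O(\sqrt{\log n}))$ [EFPR]. A nondegenerate conic meets each of its nontrivial translates in $O(1)$ points, so it contains only $O(|P-P|^{1/2})$ points of such a set.

**Outline.** We cut the allowable sequence of $P$, which underlies [U] and [FH], into square cells. A copy of $K_{3,3}$ whose vertices are not on a conic is determined up to homothety by its nine slopes. So if no conic is rich, the cells contain many homothetic copies of a few patterns. These copies produce translations that approximately preserve $P$. At a suitable scale they produce more such translations than can exist, unless $P$ has nearly maximal additive energy. That in turn forces many collinear points.

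## 2. Preliminaries

The letter $C$ denotes a large absolute constant, and the constants in $O(\cdot)$ and $\gg$ are absolute. A *conic* is the zero set of a nonzero polynomial of degree at most two. A *homothety* is a map $z\mapsto\gamma z+\beta$ with *ratio* $\gamma\ne0$. A *triangle* is an ordered noncollinear triple. The energy $\mathsf E(B)$ is the number of solutions of $b_1-b_2=b_3-b_4$ in $B$.

We use the Balog–Szemerédi–Gowers, Plünnecke–Ruzsa and Kneser theorems [TV], and the following results.

**(ST)** [ST] Given $m$ lines and $k\ge2$, only $O(m^2/k^3+m/k)$ points lie on at least $k$ of the lines.

**(Pencils)** [RW, Theorem 1], improving [CS]. Take $L$ lines through each of four distinct points that are not all collinear. Only $O(L^{11/6})$ points lie on a line from each of the four families.

**(Rich lines)** [PRRW, Theorem 2.3], quantifying [E1]. Let $A\subset\mathbb R$ be finite and $\alpha\ge C|A|^{-1/2}$. Suppose that $k$ lines, none horizontal or vertical, each contain at least $\alpha|A|$ points of $A\times A$. Then $\gg\alpha^{12}k^3/|A|^2$ of them are parallel, or $\gg\alpha^6k^2/|A|$ are concurrent.

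**(Sanders)** [Sa, Theorem 1.1]. Let $B\subset\mathbb R^2$ be finite with $|B+B|\le R|B|$, where $R\ge2$. Then $2B-2B$ contains a proper generalized arithmetic progression of rank $O(\log^6R)$ and size at least $\exp(-O(\log^7R))|B|$.

**Lemma 4.** Let $R\ge2$, and let $B\subset\mathbb R^2$ be finite with at most $R$ points on any line.

(a) If $\mathsf E(B)\ge|B|^3/R$, then $\log|B|=O(\log^7R)$.

(b) Let $U\subset\mathbb R^2$, and let $G$ be a set of homotheties, with $|B|,|U|,|G|\le RM$. If $g(b)\in U$ for at least $M^2/R$ pairs $(g,b)\in G\times B$, then $\log M\le O(\log^7R)$.

*Proof.* (a) Balog–Szemerédi–Gowers gives $B'\subset B$ of size at least $R^{-O(1)}|B|$ and doubling $R^{O(1)}$. For any arithmetic progression $Z\subset2B'-2B'$, the hypothesis on lines and Plünnecke–Ruzsa give
$$|B'||Z|/R\le|B'+Z|\le R^{O(1)}|B'|.$$
So every side of the progression in (Sanders) has length $R^{O(1)}$. Its size is therefore $\exp(O(\log^7R))$, which proves (a).

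(b) We may assume $M>R^C$. At least $M/(2R^2)$ maps in $G$ each send at least $M/(2R^2)$ points of $B$ into $U$. Take a generic linear functional $\phi$, and associate the line $y=\gamma x+\phi(\beta)$ with $g(z)=\gamma z+\beta$. Apply (Rich lines) with $A=\phi(B\cup U)$. We obtain a set $G'$ of at least $MR^{-O(1)}$ of these maps whose lines are concurrent or parallel.

If they are concurrent, then by genericity there are points $p,q$ with $g(p)=q$ for all $g\in G'$. For $u\ne q$, the points $g^{-1}u$ are distinct and collinear. Hence $|G'|M/(2R^2)\le R|U|+|G'|$, and $M\le R^{O(1)}$.

If they are parallel, let $\gamma$ be the common ratio and put $V=U/\gamma$. By Cauchy–Schwarz,
$$M^3R^{-O(1)}\le\sum_t|(B+t)\cap V|^2\le \mathsf E(B)^{1/2}|V|^{3/2}.$$
Now apply (a). ∎

### Asymptotic notation

Suppose Theorem 1 is false. Then there is a sequence of sets $P$, with $n\to\infty$, that violate its conclusion and satisfy its hypotheses with $c_0$ replaced by $o(1)$. We work along this sequence and pass to subsequences freely.

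Call $Q=Q(n)\ge2$ *small* if $Q\le\exp((\log n)^{o(1)})$. The quantity $\log n$ is small. Products of small quantities are small, and so is $\exp(C\log^7Q)$ when $Q$ is small.

Write $X\lesssim Y$ if $X\le QY$ for a small $Q$. This factor may depend on previously fixed small quantities. It is always uniform over the members of any family under discussion.

Let $N$ be the least power of two with $N\ge\max(n,d)$. Fix a small $K$ such that $N\le Kn$ and no line contains more than $K$ points of $P$.

**Proposition 5.** Some conic contains $n^{1-o(1)}$ points of $P$.

We prove this in Sections 3–6. Throughout those sections we assume, for a contradiction, that every conic contains at most $n^{1-\varepsilon}$ points of $P$, for a fixed $\varepsilon>0$.

## 3. Cells and frames

Rotate so that no connecting line is vertical. Choose a set $D=\{t_1<\dots<t_N\}$ containing all slopes of $P$. We identify subsets of $[N]$ with subsets of $D$. Put
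$$\pi_j(x,y)=y-t_jx,\qquad r_j(p)=|\{q\in P:\pi_j(q)\le\pi_j(p)\}|.$$
We call $r_j(p)$ the *rank* of $p$ at $j$. If $q$ is counted by exactly one of $r_j(p)$ and $r_{j+1}(p)$, then $pq$ has slope $t_j$ or $t_{j+1}$. Hence $|r_{j+1}(p)-r_j(p)|\le2K$.

An *edge* is an ordered pair $(p,q)$ of distinct points of $P$. If its slope is $t_j$, then $r_j(p)=r_j(q)$, and we place the edge at $(j,r_j(p))\in[N]^2$.

All scales $L,M,\lambda$ below are powers of two not exceeding $N$. An *$L$-cell* is a product $c=I\times J$ of two dyadic intervals of length $L$ in $[N]$. The cells with a given $I$ form a *column*. Put
$$W_c=\{p\in P:r_j(p)\in J\text{ for some }j\in I\}.$$
This set contains both ends of every edge in $c$. The bound on changes of rank gives three facts.

- **(C1)** For $j\in I$ and $p\in W_c$, the rank $r_j(p)$ is within $2KL$ of $J$. In particular $|W_c|=O(KL)$.
- **(C2)** A set of points whose ranks at some $j\in I$ differ by at most $L$ meets $O(K)$ of the sets $W_c$ in column $I$. This applies in particular to a single point.
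- **(C3)** For $M\le L$, the edges with both ends in $W_c$ and slope in $I$ lie in $O(K(L/M)^2)$ $M$-cells.

An edge in the $L$-cell $c$ is *$L$-conical* if its ends lie on a conic containing at least $L^{3/4}$ points of $W_c$.

**Lemma 6.** For $\lambda\ge CK^2$, the number of $\lambda$-conical edges is $O(KN^2\lambda^{-1/4}+n^{2-\varepsilon})$.

*Proof.* Let $L\ge\lambda$, and let $W\subset P$ have $O(KL)$ points. Call a conic *heavy* if it contains at least $L^{3/4}$ points of $W$. Since $L^{3/4}>2K$, heavy conics are nondegenerate, so any two share at most four points.

In any family of at most $L^{3/4}/8$ heavy conics, each has at least half of its points of $W$ on no other member. Such a family satisfies
$$\sum_\Gamma|\Gamma\cap W|\le2|W|,\tag{1}$$
so it has only $O(KL^{1/4})<\lfloor L^{3/4}/8\rfloor$ members. It follows that (1) holds for the family of all heavy conics.

Apply (1) to $W=W_c$ for each $2L$-cell $c$. The edges in $c$ that are $L$-conical but not $2L$-conical lie on heavy conics with fewer than $(2L)^{3/4}$ points of $W_c$. There are $O(KL^{7/4})$ such edges in $c$, and $O(KN^2L^{-1/4})$ in all.

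Finally, (1) with $L=N$ and $W=P$ shows that at most $2n^{2-\varepsilon}$ edges are $N$-conical. Sum over $L=\lambda,2\lambda,\dots,N/2$. ∎

A *frame* is a sextuple $(a_1,a_2,a_3;b_1,b_2,b_3)$ of points of $P$ that lies on no conic and has $a_1,a_2,a_3$ noncollinear. Its *edges* are the nine pairs $(a_i,b_j)$. The next lemma is the parallel-redrawing form of the Bolker–Roth theorem on the rigidity of $K_{3,3}$ [BR].

**Lemma 7.** Two frames whose corresponding edges are parallel are homothetic.

*Proof.* Denote the second frame by primes. Let $f(z)$ be the determinant of the $3\times3$ matrix with rows
$$\big(z-a_i,\ \det(a_i',z-a_i)\big),\qquad i=1,2,3.$$
The minors $\det(z-a_i,z-a_k)$ are affine in $z$, so $\deg f\le2$. Clearly $f(a_i)=0$. At $z=b_j$, the last entry of row $i$ equals $\det(b_j',b_j-a_i)$. So the last column is a combination of the first two, and $f(b_j)=0$. As the frame lies on no conic, $f\equiv0$.

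Put $v=a_2-a_1$. Then
$$f(a_1+uv)=\pm u(u-1)\det(a_1'-a_2',v)\det(v,a_1-a_3),$$
so $a_1'a_2'$ is parallel to $a_1a_2$. The same holds for the other two sides. Hence a homothety takes each $a_i$ to $a_i'$. It takes $b_j$ to $b_j'$, because at least two of the lines $a_ib_j$ are distinct. ∎

Two disjoint sets are *$I$-complete* if every line joining a point of one to a point of the other has slope in $I$. An *$(L,Q)$-system* is a set of at least $(N/L)^2/Q$ $L$-cells $c=I\times J$, each equipped with an $I$-complete pair $A_c,B_c\subset W_c$ such that $|A_c|,|B_c|\ge L/Q$.

**Lemma 8.** For each small $Q$ there are small $\lambda\le Q_1$ with the following property. Take any $(L,Q)$-system with $L\ge Q_1$, and forbid any set of at most $N^2/Q_1$ edges. Then there are at least $N^2/Q_1$ pairs $(c,e)$ such that:

- $e=(a_1,b_1)$ is not forbidden;
- $e$ extends to a frame with all $a_i\in A_c$, all $b_j\in B_c$, and all nine edges in one $\lambda$-cell.

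We call these *framed pairs*, and fix one frame for each.

*Proof.* There are at least $N^2/Q^3$ pairs $(c,e)$ with $e\in A_c\times B_c$. By (C2), each edge occurs $O(K)$ times. Take $\lambda$ of order $(KQ)^C$ and $Q_1=\lambda^3$. By Lemma 6, at least half of the pairs remain after we delete forbidden and $\lambda$-conical edges.

Group the remaining pairs according to $c$ and the $\lambda$-cell of $e$. There are $O(K(N/\lambda)^2)$ groups, each with $O(K^2\lambda^2)$ members. So at least $(N/\lambda)^2(KQ)^{-O(1)}$ groups have at least $\lambda^2(KQ)^{-O(1)}$ members.

Such a group is a bipartite graph on $O(K\lambda)$ vertices. Only $O(K^3\lambda^2)$ triples of these vertices are collinear or have a repeated point. By Hölder's inequality, some triangle $a_1,a_2,a_3\in A_c$ has a set $B$ of common neighbours with
$$|B|\ge\lambda(KQ)^{-O(1)}\ge\lambda^{3/4}.$$
No conic contains both the triangle and $B$, since the edges are not $\lambda$-conical. The polynomials of degree at most two vanishing on the triangle form a three-dimensional space. Hence three points of $B$ complete a frame. Each of these groups thus supplies a framed pair. ∎

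By Lemma 7, the chosen frames with slopes in a given dyadic interval of length $M\ge\lambda$ fall into at most
$$(M/\lambda)\lambda^9=M\lambda^8\tag{2}$$
homothety classes.

## 4. Complete four-partite graphs at every scale

**Lemma 9.** For each small $Q$ there is a small $Q_2$ such that every $(L,Q)$-system with $L\ge Q_2$ satisfies $\sum_ce_c\ge N^2/Q_2$. Here, for $c=I\times J$, $e_c$ counts the edges with both ends in $A_c$ and slope in $I$.

*Proof.* Take $\lambda,Q_1$ from Lemma 8, with nothing forbidden. Let $M$ be a power of two of order $\exp(C\log^7(KQ_1))$, and put $Q_2=CK^3M^2Q_1$. Both are small. Suppose that $\sum e_c<N^2/Q_2$.

Group the framed pairs $(c,e)$ according to $c$ and the $M$-cell $c'=I'\times J'$ of $e$. There are $O(K(N/M)^2)$ groups, each with $O(K^2M^2)$ members. Call a group *spoiled* if two points of $A_c\cap W_{c'}$ determine a slope in $I'$. By (C2), only $O(K\sum e_c)$ groups are spoiled. They contain fewer than half of the framed pairs. So some unspoiled group has $\gg M^2/(KQ_1)$ members.

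For this group put $A=A_c\cap W_{c'}$ and $B=B_c\cap W_{c'}$. All the functionals $\pi_j$ with $j\in I'$ induce the same strict order on $A$. In each frame, $a_1$ and $a_2$ are $O(K\lambda)$ places apart in this order, by (C1) for the frame's $\lambda$-cell. So only $O(K^2M\lambda)$ pairs $(a_1,a_2)$ occur.

Associate with each framed pair the homothety
$$g(z)=\frac{z-a_1}{x(a_2)-x(a_1)},$$
where $x(\cdot)$ is the first coordinate. Let $G$ be the set of these maps, so $|G|=O(K^2M\lambda)$. The point $g(b_1)$ depends only on the homothety class of the frame. By (2), these points form a set $U$ of size at most $M\lambda^8$.

Since $g$ determines $a_1$, distinct members of the group give distinct pairs $(g,b_1)$. Lemma 4(b) now applies with $R=(KQ_1)^{O(1)}$, and contradicts the choice of $M$. ∎

**Lemma 10.** For each $L$-cell $c=I\times J$, let $E_c$ be a set of edges with ends in $W_c$ and slopes in $I$. Suppose that $\sum|E_c|\ge N^2/Q$. Then there is an $(L,(KQ)^{O(1)})$-system in which $A_c$ consists of first ends, and $B_c$ of second ends, of edges of $E_c$.

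*Proof.* At least $(N/L)^2(KQ)^{-O(1)}$ cells have $|E_c|\ge L^2/(2Q)$. Fix one. Order $W_c$ by $y-tx$, once for $t$ just below the slopes in $I$ and once for $t$ just above them. A pair has slope in $I$ exactly when these two orders disagree on it.

Cut each order into $b=\lceil CK^2Q\rceil$ nearly equal consecutive blocks. At most $2|W_c|^2/b\le|E_c|/2$ edges have both ends in a common block. Classify the points by their two blocks. Some ordered pair of classes, differing in both blocks, carries at least $|E_c|/(2b^4)$ edges of $E_c$. These two classes are $I$-complete. Let $A_c$ and $B_c$ be the sets of first and second ends of those edges. ∎

**Proposition 11.** For each small $Q$ there is a small $Q'$ with the following property. Let $L\ge Q'$, and let $E$ be a set of at least $N^2/Q$ edges. Then at least $(N/L)^2/Q'$ $L$-cells $c=I\times J$ have four pairwise $I$-complete sets
$$A_c,\ B_c,\ B_c',\ B_c''\subset W_c,$$
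each of size at least $L/Q'$. Moreover, every point of $A_c$ is the first end of an edge of $E$ with slope in $I$.

*Proof.* Apply Lemma 10, taking $E_c$ to be the edges of $E$ in $c$. This gives pairs $(A_c^1,B_c)$. Lemmas 9 and 10 then give a system of pairs $(A_c^2,B_c')$ inside the sets $A_c^1$. A second application of both gives pairs $(A_c,B_c'')$ inside the sets $A_c^2$. ∎

## 5. Approximate symmetries

For a triangle $X$ and a set $I$ of slopes, define
$$X^I=\{z\in\mathbb R^2:\text{ for each }x\in X,\text{ some line with slope in }I\text{ contains }x\text{ and }z\}.$$
For a homothety $g$ we have $(gX)^I=g(X^I)$. If $X\subset P$, then $P\subset X^D$.

**Lemma 12.** Let $I\subset D$ have size $L$, and let $W\subset P$ have size $\lesssim L$. Then $\sum_{X\subset W}|X^I|\lesssim L^4$, where the sum is over triangles.

*Proof.* There are $\lesssim L^2$ lines that meet $W$ and have slope in $I$. A point on exactly $k$ of them belongs to at most $(Kk)^3$ sets $X^I$, and to none unless $2\le k\le L$. By (ST), each dyadic range of $k$ contributes $\lesssim k^3(L^4/k^3+L^2/k)\lesssim L^4$. ∎

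In particular, we may fix a small $\kappa$ such that at least $n^3/2$ triangles $X\subset P$ satisfy $|X^D|\le\kappa n$. Define
$$H=\{h\in\mathbb R^2:|P\cap(P+h)|\ge n/(2\kappa)\}.$$

**Lemma 13.**

(a) $|P+H|\lesssim n$.

(b) If $|P+T|\lesssim n$, then $|T|\lesssim|H|$.

(c) Let $|U|\lesssim n$, and let $G$ be a finite set of homotheties with $|gU\cap P|\gtrsim n$ for all $g\in G$. Then the members of $G$ have $\lesssim1$ distinct ratios.

*Proof.* We begin with a claim. Let $S$ be a set of homotheties with $|gP\cap P|\gtrsim n$ for all $g\in S$. Then $|S^iP|\lesssim n$ for each fixed $i$, where $S^i$ is the set of $i$-fold compositions.

To see this, let $\Phi(V)$ be the set of points lying on at least $k$ lines that meet $V$ and have slope in $D$. For a suitable $k\gtrsim n$ we have $gP\subset\Phi(P)$ for all $g\in S$: join a point of $gP$ to the points of $gP\cap P$. The operator $\Phi$ is monotone and commutes with homotheties, so $S^iP\subset\Phi^i(P)$. By (ST), $|V|\lesssim n$ implies $|\Phi(V)|\lesssim n$. This proves the claim, and (a) is a special case.

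(b) Consider the triples $X+t$, where $t\in T$ and $X\subset P$ is a triangle with $|X^D|\le\kappa n$. They all lie in $(P+T)^3$. So one triangle $X_0$ arises for every $t$ in a set $T'$ with $|T'|\gtrsim|T|$. Then $P+T'\subset X_0^D$ and $|X_0^D|\le\kappa n$. By Cauchy–Schwarz,
$$\sum_{t,t'\in T'}|(P+t)\cap(P+t')|\ge|T'|^2n/\kappa.$$
Hence $t-t'\in H$ for at least $|T'|^2/(2\kappa)$ pairs, and $|H|\ge|T'|/(2\kappa)$.

(c) We use the commutator argument familiar from growth in the affine group. We may assume that the ratios in $G$ are distinct. By Cauchy–Schwarz inside $U$, there is a $g_0$ such that $|g^{-1}P\cap g_0^{-1}P|\gtrsim n$ for $\gtrsim|G|$ maps $g$. Let $S_0$ consist of the corresponding maps $gg_0^{-1}$. The claim applies to $S=S_0\cup S_0^{-1}$. We may assume $|S_0|\ge2$.

If two members of $S_0$ do not commute, their commutator is the translation by some $v\ne0$. Conjugating, we see that $S^6$ contains the translation by $\gamma v$ for every ratio $\gamma$ in $S_0$. As lines contain at most $K$ points of $P$, we get $|S^6P|\ge|S_0|n/K$.

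Otherwise the members of $S_0$ have a common fixed point. Considering the lines through it gives $|SP|\ge|S_0|(n-1)/K$. In both cases $|G|\lesssim|S_0|\lesssim1$. ∎

## 6. Proof of Proposition 5

### Step 1. Choosing a scale

Let $P_0$ be the set of $p\in P$ such that $p+h\in P$ for at least $|H|/(4\kappa)$ elements $h\in H$. By the definition of $H$, we have $|P_0|\ge n/(4\kappa)$.

Call $(p,j)$ *active* if $p\in P_0$ and $p$ is the first end of an edge of slope $t_j$. There are at least $|P_0|(n-1)/K\gtrsim N^2$ active pairs. So there is a small $Q_0$ such that, however we label the active pairs by powers of two up to $N$, some label occurs at least $N^2/Q_0$ times.

Take $Q'$ from Proposition 11 with $Q=4Q_0^2$. Let $L_*$ be the least power of two with $L_*\ge2KQ'$, and put
$$m=\lceil CKQ'^2|P+H|/n\rceil.$$
Both $L_*$ and $m$ are small.

If $|H|\ge m$, choose for each $j$ an $m$-element set $H_j\subset H$ minimizing the diameter $w_j$ of $\pi_j(H_j)$. We have $w_j>0$, since $m$ collinear elements of $H$ would give $|P+H|\ge mn/K$. If $|H|<m$, put $w_j=\infty$. In both cases define
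$$\ell_j(p)=|\{q\in P:|\pi_j(q)-\pi_j(p)|\le w_j\}|.$$

Label each active pair $(p,j)$ by the least power of two that is at least $\max(\ell_j(p),L_*)$. Let $L$ be the most frequent label, and keep only the pairs with this label.

For each dyadic interval $I$ of length $L$ and each $p$, discard the pairs $(p,j)$ with $j\in I$ if there are fewer than $L/(2Q_0)$ of them. At least $N^2/(2Q_0)$ pairs remain. Choose $j(I)\in I$ occurring in the most remaining pairs, and let $P_I$ be the set of points paired with it. Then $\sum_I|P_I|\ge N^2/(2Q_0L)$.

Each $p\in P_I$ is the first end of at least $L/(2Q_0)$ edges with slope in $I$. Apply Proposition 11 to the set of all these edges. We obtain cells $c=I\times J$ and sets $A_c,B_c,B_c',B_c''$, with $A_c\subset P_I\subset P_0$. For $p\in A_c$ and $j=j(I)$,
$$\ell_j(p)\le L,\qquad\text{and}\qquad \ell_j(p)>L/2\ \text{ unless }L=L_*.\tag{3}$$
In particular, if $|H|<m$ then $L\ge n$.

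### Step 2. A common translation in each column

This step applies only when $|H|\ge m$. There are $\gtrsim N/L$ columns containing at least $N/(2Q'L)$ of our cells. Fix such a column $I$ and put $j=j(I)$.

There are at least $mN/(2Q'^2)$ triples $(c,p,h)$ with $c$ in this column, $p\in A_c$ and $h\in H_j$. Map each triple to $(c,p+h)$. For a fixed value of $p+h$, the possible points $p$ have $\pi_j$-values within $w_j$ of one another. By (3), their ranks differ by at most $L$. So by (C2) the image has size $O(K|P+H|)$.

By the choice of $m$, this is at most half the number of triples. Hence there are $\gg N$ coincidences $p+h=p'+h'$ with $p,p'$ in the same $A_c$ and $h\ne h'$. Pigeonhole on $(h,h')$. We obtain $h_I\ne0$ such that the sets
$$A_c^*=\{p\in A_c:p+h_I\in A_c\}$$
have total size $\gtrsim N$ over the column.

Keep only the cells in these columns that have $|A_c^*|\gtrsim L$. With a suitable threshold, $\gtrsim(N/L)^2$ cells remain.

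### Step 3. The scale is not small

Suppose that $L$ is small. Then $L<n$, so Step 2 applies. Consider $p\in A_c^*$ and $q\in B_c$, with $q$ off the line through $p$ and $p+h_I$. Since $|B_c|\ge L/Q'\ge2K$, (C2) shows that there are $\gtrsim N^2$ distinct such pairs.

For $v=p-q$, the vectors $v$ and $v+h_I$ have different slopes, both in $I$. These two slopes determine $v$. So our pairs have at most $(N/L)L^2\lesssim n$ distinct differences, and $\mathsf E(P)\gtrsim n^3$. Lemma 4(a) then says that $n$ is small, which is absurd.

Passing to a subsequence, we may therefore assume that $\log L\ge(\log n)^a$ for a fixed $a>0$. Thus $L$ eventually exceeds every small quantity.

### Step 4. Many homothetic triangles

The pairs $(B_c,B_c')$ form a system with a small parameter. Let $\lambda,Q_1$ be given for it by Lemma 8.

Call an edge $(a,b)$ *typical* if, for at least $n/2$ points $r\in P$, the triple $(a,b,r)$ is a triangle with $|(a,b,r)^D|\le Q_3n$. By Lemma 12, we can choose a small $Q_3$ so that at most $N^2/Q_1$ edges are not typical. Forbid those edges. By Lemma 8, some column $I$ has $\gtrsim NL$ framed pairs. Fix this column.

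Extend each framed pair $(c,(a_1,b_1))$ to the triangles $(a_1,b_1,z)$, where $z\in B_c''$ is off the line $a_1b_1$. This gives $\gtrsim NL^2$ triangles, each arising $O(K)$ times. By Lemma 12, the sum of $|X^I|$ over them is $\lesssim(N/L)L^4$. So we may keep $\gtrsim NL^2$ distinct triangles, all with $|X^I|\lesssim L$.

By (2), the frames fall into $\lesssim L$ homothety classes. The point $z$ is joined by slopes in $I$ to the four frame points $a_1,a_2,a_3,b_1$, which are not all collinear. Once the frame is normalized by a homothety, (Pencils) leaves $O(L^{11/6})$ positions for $z$. So our triangles fall into $\lesssim L^{17/6}$ homothety classes.

Take the largest class. It has the form $\{gX:g\in G\}$, where
$$|G|\gtrsim NL^{-5/6}.$$
Put $U=X^I$, so $|U|\lesssim L$. For each $g$, choose a cell $c(g)$ from which $gX$ arose. Since $A_{c(g)}$ is $I$-complete to the other three sets,
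$$A_{c(g)}\subset gU.\tag{4}$$

### Step 5. The homotheties have few ratios

We show that the members of $G$ have $\lesssim1$ distinct ratios. If $|H|<m$, then $L\ge n$, and this follows from (4) and Lemma 13(c).

Otherwise, let $G_0\subset G$ contain exactly one map of each ratio, and write $\gamma_g$ for the ratio of $g$. Put $Z_g=g^{-1}A^*_{c(g)}$. Then $|Z_g|\gtrsim L$, and (4) gives
$$Z_g\subset U,\qquad Z_g+h_I/\gamma_g\subset U.$$
By Cauchy–Schwarz, some $g_0\in G_0$ satisfies $\sum_{g\in G_0}|Z_g\cap Z_{g_0}|\gtrsim|G_0|L$.

Map each pair $(z,g)$ counted by this sum to $z+h_I/\gamma_g\in U$. Given the image, $z$ lies on a known line parallel to $h_I$. This line contains at most $K$ points of $Z_{g_0}$, and $z$ then determines $\gamma_g$. Hence $|G_0|L\lesssim K|U|$, so $|G_0|\lesssim1$.

Restrict to the most common ratio, and rescale $X$ and $U$. We obtain a set $S\subset\mathbb R^2$ with $|S|\gtrsim NL^{-5/6}$ such that each $X+s$, $s\in S$, is one of our triangles. Writing $A_s$ for the corresponding set $A_c$, we have $A_s\subset U+s$.

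### Step 6. Too many symmetries

Fix $s\in S$ and put $j=j(I)$. We claim that every point has $\lesssim1$ representations as $p+h$ with $p\in A_s$ and $h\in H$. This is clear if $|H|<m$.

Otherwise, choose a maximal subset of $A_s$ whose $\pi_j$-values differ pairwise by more than $2w_j$. The strips $\{q:|\pi_j(q)-\pi_j(p)|\le w_j\}$ around its points are disjoint. By (3), each contains more than $L/2$ points of $P$. All but the two outermost strips lie between two points of $A_s$, whose ranks differ by $O(KL)$. So there are $O(K)$ strips.

It follows that $\pi_j(A_s)$ is covered by $O(K)$ intervals of length $4w_j$. By the minimality of $w_j$, any interval of this length contains $\pi_j(h)$ for only $O(m)$ elements $h\in H$. This proves the claim.

Since $A_s\subset P_0$, the claim gives $|(A_s+H)\cap P|\gtrsim L|H|$. In particular $L|H|\lesssim N$, and
$$|(P-s)\cap(U+H)|\gtrsim L|H|.$$
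So every point of $P-s$ lies on $\gtrsim L|H|$ lines that meet $U+H$ and have slope in $D$. There are $\lesssim L|H|N$ such lines, and this family does not depend on $s$. By (ST),
$$|P-S|\lesssim\frac{N^2}{L|H|}+N\lesssim\frac{N^2}{L|H|}.\tag{5}$$

Write $X=(x_1,x_2,x_3)$. For each $s\in S$, the edge $(x_1+s,x_2+s)$ is typical. So at least $n/2$ points $y\in P-s$ give a triangle with $|(x_1,x_2,y)^D|\le Q_3n$. By (5), a single $y$ serves for all $s$ in a set $T\subset S$ with
$$|T|\gtrsim |S|\,n\cdot\frac{L|H|}{N^2}\gtrsim L^{1/6}|H|.$$

For $s\in T$, the set $P-s$ contains $x_1,x_2,y$, so it lies in $(x_1,x_2,y)^D$. Hence $|P-T|\lesssim n$, and Lemma 13(b) gives $|T|\lesssim|H|$. Thus $L\lesssim1$, contrary to Step 3. This proves Proposition 5. ∎

## 7. Proof of Theorem 1

Let $\Omega$ be the conic given by Proposition 5, and put $A=P\cap\Omega$. It is nondegenerate because $|A|>2K$.

A complex affine change of coordinates takes $\Omega$ to $\{(x,x^2)\}$ or $\{(x,1/x)\}$. The parameter $x$ identifies it with the group $\mathbb G=\mathbb C$ or $\mathbb C^*$, whose law we write as $\oplus$. We arrange that the identity lies in $A$. The chord through $a\ne b$ has slope $\chi(a\oplus b)$, where $\chi(y)=y$ or $\chi(y)=-1/y$ respectively.

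This is the classical group law on a conic. The original real points form a subgroup isomorphic to $\mathbb R$, $\mathbb R\times\mathbb Z/2$ or $\mathbb R/\mathbb Z$, for a parabola, hyperbola or ellipse respectively.

Put $\Sigma=A\oplus A\supset A$. Then $|\Sigma|\le d+n\le n^{1+o(1)}$, and Plünnecke–Ruzsa gives $|\Sigma\oplus\Sigma|\le n^{1+o(1)}$.

**Lemma 14.** Let $\Gamma\subset\mathbb G^2$ be an irreducible curve of bounded degree that is not a coset of a subgroup. Then $|\Gamma\cap\Sigma^2|\le n^{2/3+o(1)}$.

*Proof.* We use the translation argument of [ENR]. In a real rational parameter on $\Omega$, translations by real points are real Möbius maps. We may assume that $\Gamma$ is defined over $\mathbb R$ in these coordinates, since otherwise it has $O(1)$ real points.

The translation stabilizer of $\Gamma$ is finite, because $\Gamma$ is not a coset. It is trivial if $\mathbb G=\mathbb C$. If $\mathbb G=\mathbb C^*$, it is defined by monomial equations of bounded degree, so it has bounded order. Split $(\Sigma\oplus\Sigma)^2$ into $O(1)$ classes, so that no two points of a class differ by an element of the stabilizer.

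There are $n^{2+o(1)}$ distinct translates of $\Gamma$ by elements of $\Sigma^2$. Each contains at least $|\Gamma\cap\Sigma^2|$ points of $(\Sigma\oplus\Sigma)^2$. By Bézout's theorem, two translates meet in $O(1)$ points, and two points of a class lie on $O(1)$ translates. Under these conditions, $u$ points and $v$ real curves of bounded degree have $O((uv)^{2/3}+u+v)$ incidences [PS]. The total number of incidences is therefore at most $n^{8/3+o(1)}$, which proves the lemma. ∎

For $q=(q_1,q_2)\notin\Omega$, let $f_q(x)$ be the slope from $q$ to the point of $\Omega$ with parameter $x$:
$$f_q(x)=\frac{x^2-q_2}{x-q_1}\qquad\text{or}\qquad f_q(x)=\frac{1-q_2x}{x(x-q_1)}.$$
This rational function has degree two. An irreducible coset curve is parametrized by $(\alpha u+\alpha',\beta u+\beta')$ in the additive case, and by $(\alpha u^i,\beta u^j)$ with $\gcd(i,j)=1$ in the multiplicative case.

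Suppose that the curve $f_q(x)=\chi(y)$ contains a coset curve. Comparing degrees in $u$ shows that $\mathbb G=\mathbb C^*$ and that $f_q$ is a monomial. So $q$ is the centre of $\Omega$.

Suppose next that $f_q(x)=f_{q'}(y)$ contains a coset curve. Comparing degrees shows that this curve is $y=\varphi(x)$, where $\varphi(x)=\alpha x+\beta$ or $\varphi(x)=\alpha x^{\pm1}$ respectively. Each such $\varphi$ extends to an affine automorphism of the plane preserving $\Omega$. The quadratic polynomial
$$\det(\varphi(z)-q',\,z-q)$$
vanishes on $\Omega$ and at $q\notin\Omega$, so it is identically zero. This forces $\varphi$ to be a homothety with $\varphi(q)=q'$. A homothety preserving $\Omega$ is the identity or the reflection in its centre.

Now take $k\le n^{1/10}$ points of $P\setminus\Omega$, none the centre and no two symmetric about it. Consider the $k$ sets $f_q(A)$ and the set of chord slopes of $A$. By Lemma 14 and the last two paragraphs, each has at least $|A|-n^{2/3+o(1)}$ elements, and any two share at most $n^{2/3+o(1)}$. Hence
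$$d\ge(k+1)|A|-n^{9/10}.$$

It follows that the largest possible $k$ is $n^{o(1)}$. For this $k$ we have $|P\setminus\Omega|\le2k+1$, and therefore $d\ge(k+1)n-2n^{9/10}$. For large $n$ this gives $|P\setminus\Omega|\le2d/n$. It also gives $k=0$ if $d\le1.9n$.

So the sets in our sequence eventually satisfy the conclusion of Theorem 1. This contradiction proves the theorem. ∎

## 8. Proof of Corollary 3

By Theorem 1, $P$ consists of a set $A$ on a nondegenerate conic and possibly its centre. We use the group law above.

Let $A_0$ be the set of $a\in A$ such that $a\oplus a$ is not a sum of two distinct elements of $A$. At least a third of $A_0$ lies in a branch or short arc that is Freiman-isomorphic to a set of reals. This part has no three-term progression, and its sumset has size at most $d+n=O(n)$. For progression-free sets of reals, $|B+B|/|B|\to\infty$ as $|B|\to\infty$ [R]. Hence $|A_0|=o(n)$, and
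$$|A\oplus A|\le(3/2+o(1))n.$$

Let $F$ be the stabilizer of $A\oplus A$, and suppose that $A$ meets $k$ cosets of $F$. Kneser's theorem gives $|A\oplus A|\ge(2k-1)|F|$, while $k|F|\ge n-1$. So $k\le2$ and $F$ is a large finite subgroup. The conic is therefore an ellipse. After an affine map it is a circle, and the cosets of $F$ are regular polygons.

Suppose that $k=1$. Every element of the coset containing $A\oplus A$ has at least $2|A|-|F|>2$ representations, hence one with distinct summands. So $A$ determines all $|F|$ directions of the polygon. If $|F|$ is even, the centre adds no directions. If $|F|$ is odd, it would add $|A|$ directions, which is impossible. Thus $d=|F|$, and we are in case 1.

Suppose that $k=2$. Then $|F|=(1/2+o(1))n$, and $A$ fills all but $o(n)$ points of both cosets. Again every sum has a representation with distinct summands, so $3|F|\le d<3n/2$. Hence
$$2|F|<n\le|A|+1\le2|F|+1.$$
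Both cosets are full and the centre belongs to $P$. This is case 2. ∎
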